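\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHS}{\mathrm{SH}^{S^1}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\BA}{\mathbb A}
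\newcommand{\BP}{\mathbb P}
\newcommand{\BG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Nonabelian Poincar\'e duality for algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove nonabelian Poincar\'e duality for smooth varieties of any dimension $d$ in characteristic zero. If a motivic space $Y$ is built from $d$-fold $\BP^1$-suspensions, $d\geq 2$, then the space of maps $X\to Y$ trivialized away from finitely many points is motivically equivalent to the space of all maps. The condition on $Y$ is sharp, and on surfaces it holds for classifying spaces of split simply connected groups. We deduce that for $X$ proper the homology of the mapping space is the chiral homology, in the sense of Francis and Gaitsgory, of a chiral algebra whose fiber is the homology of the $d$-fold $\BP^1$-loop space of $Y$.
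\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In topology, nonabelian Poincar\'e duality recovers the space of maps from a closed $n$-manifold to an $(n-1)$-connected pointed space from the maps supported in finitely many small discs; see \cite{Sa}, \cite[Theorem 5.5.6.6]{Lu} and \cite{AF}. In algebraic geometry there is such a theorem on curves. Gaitsgory \cite{Ga1} and Gaitsgory--Lurie \cite{GL} showed that the space of $G$-bundles trivialized away from finitely many points has homologically contractible fibers over the stack of all $G$-bundles. The homology of this stack is therefore the chiral homology, in the sense of \cite{BD}, of a chiral algebra made from the affine Grassmannian. This is a main ingredient in the proof of Weil's conjecture on Tamagawa numbers for function fields.

\medskip

Francis and Gaitsgory \cite{FG} constructed the linear half of this picture in every dimension: chiral algebras, their equivalence with factorization coalgebras, and chiral homology. They proposed these objects as the algebro-geometric form of $\mathcal E_n$-algebras, and singled out the local-to-global principle as the main global reason to study them. Above dimension one, however, the local-to-global theorems for mapping spaces that we know of have affine or infinitesimal targets, as in \cite[Corollary 6.4.4]{FG} and \cite{HK}.

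\medskip

This paper supplies a nonlinear half. We prove nonabelian Poincar\'e duality, and the contractibility of the space of rational maps, on every smooth variety in characteristic zero. The duality is an equivalence of unstable motivic homotopy types, and we determine exactly the targets for which it holds.

\ssec{What should the duality say?}

\sssec{}
The statement for curves cannot be copied literally. By Hartogs' theorem, a trivialization of a $G$-bundle on the complement of a point of a smooth surface extends across the point, so the naive local Grassmannian is trivial. This difficulty disappears once $BG$ is replaced by its motivic homotopy type. Our targets will thus be motivic spaces $Y$, and the mapping space is the motivic space $\Map(X,Y):T\mapsto Y(X\times T)$.

\sssec{}
Ordinary connectivity of $Y$ is not enough. The constant Eilenberg--Mac Lane space $K(\mathbb Z,m)$ is as connected as one likes, but it has no nontrivial sections with nowhere dense support on a smooth scheme.

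The algebraic disc modulo its boundary is $S^{2d,d}=\BA^d/(\BA^d-0)\simeq(\BP^1)^{\wedge d}$. So we let $\cC_d$ be the class of pointed motivic spaces that become contractible when $S^{2d,d}$ is made contractible. These are the weakly $S^{2d,d}$-cellular spaces of Asok, Bachmann and Hopkins \cite{ABH}; see Section \ref{ss:cell}. The class contains all $d$-fold $\BP^1$-suspensions, and is closed under colimits and extensions.

\ssec{Contents}

We fix a field $k$ of characteristic $0$, a smooth $k$-scheme $X$ of pure dimension $d$, and an integer $q$ with $1\leq q\leq d$. The main case is $q=d$.

\sssec{The Grassmannian}
For a smooth $k$-scheme $T$, call a closed subset $Z\subset X\times T$ \emph{small} if all its fibers over $T$ have dimension at most $d-q$. Let $F$ be a presheaf of pointed spaces, or of spectra, on smooth $X$-schemes. We define presheaves on smooth $k$-schemes by
$$\Gamma(F)(T)=F(X\times T),\qquad \Rat^q(F)(T)=\colim_{Z\text{ small}}F(X\times T-Z),$$
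$$\Gr^q(F)=\fib\bigl(\Gamma(F)\to\Rat^q(F)\bigr).$$
We omit $q$ when $q=d$. Thus $\Gr(F)$ classifies sections of $F$ together with a trivialization away from finitely many points. If $X$ is not proper, the points may escape to infinity. If $Y$ is defined over $k$, then $\Gamma(Y)=\Map(X,Y)$, and the sections supported at $r$ given distinct rational points form the space $(\Omega^{2d,d}Y)^r$.

\sssec{Duality}
A map of presheaves of spaces is a \emph{stable equivalence} if it induces a motivic equivalence of $S^1$-suspension spectra. Such a map induces an isomorphism on every cohomology theory represented by a motivic spectrum. A motivic or stable equivalence is \emph{universal} if it remains one after any base change of presheaves. A pointed motivic space over $X$ is \emph{locally in} a class of spaces over $k$ if, Nisnevich-locally on $X$, it is pulled back from a member of that class.

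\begin{theorem}\label{t:main}
Let $Y$ be a pointed motivic space over $X$ which is locally in $\cC_n$, where $n=\max(q,2)$.

\smallskip
\noindent{\em(a)} If $q=d$, the base point $\pt\to\Rat(Y)$ is a universal motivic equivalence. In particular,
$$\Gr(Y)\longrightarrow\Gamma(Y)$$
is a universal motivic equivalence, and $\Rat(\Omega Y)$ is motivically contractible.

\smallskip
\noindent{\em(b)} For any $q$, the maps $\pt\to\Rat^q(Y)$ and $\Gr^q(Y)\to\Gamma(Y)$ are universal stable equivalences.
\end{theorem}

For example, $Y$ can be the fiberwise Thom space of a vector bundle of rank at least $n$. If $G$ is split, semisimple and simply connected, then $BG\in\cC_2$ (Proposition \ref{p:BG}). So part (a) applies to $BG$ on curves and surfaces, and part (b) applies to $BG$ with $q=2$ in all higher dimensions.

\medskip

The hypothesis is sharp. Let $\tau_dY\to Y$ be the universal map to $Y$ from an object of $\cC_d$.

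\begin{cor}\label{c:sharp}
Let $d\geq 2$, and let $Y$ be any pointed motivic space over $k$. Then $\Gr(Y)$ is motivically equivalent to $\Map(X,\tau_dY)$. If $X$ has a rational point, then $\Gr(Y)\to\Map(X,Y)$ is a motivic equivalence if and only if $Y\in\cC_d$.
\end{cor}

For $X=\BA^d$ this is a delooping theorem: it reconstructs $\tau_dY$ from configurations of points of $\BA^d$ labelled by $\Omega^{2d,d}Y$.

\sssec{Chiral homology}
Let $C_*$ denote de Rham homology. In Section \ref{s:chiral} we linearize Theorem \ref{t:main}, using the chiral Koszul duality of \cite{FG}:

\begin{theorem}\label{t:chiral}
Let $k$ be algebraically closed, let $X$ be proper and connected, and let $Y\in\cC_{\max(d,2)}$. There is a chiral Lie algebra $\cA_Y$ on $X$, natural in $Y$, whose $!$-fiber at each closed point is $C_*(\Omega^{2d,d}Y)[-1]$, and for which
$$\int_X\cA_Y\simeq C_*\bigl(\Map(X,Y)\bigr).$$
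\end{theorem}

\sssec{The method}
We first prove that $\Rat^q$ kills every $q$-effective $S^1$-spectrum (Section \ref{s:stable}). Sections of a motivic localization are inaccessible, but $\Rat^q$ turns out to preserve motivic equivalences of Nisnevich sheaves of spectra. This allows us to work with the unlocalized Thom space, whose sections are locally $q$-tuples of functions and can be put in general position. In Section \ref{s:loop} we pass from spectra to their infinite loop spaces. In Section \ref{s:proof} we resolve an arbitrary target by infinite $\BP^1$-loop spaces.

\ssec{Relation to earlier work}

\sssec{}
The abelian prototype of Theorem \ref{t:main} is the duality for equidimensional cycles of Friedlander--Lawson \cite{FL} and Friedlander--Voevodsky \cite{FV}. From \cite{FV} we take the use of flattening and the cdh topology, and Lemma \ref{l:move} is a simple form of Suslin's moving technique \cite{Su}. For spectra, Levine \cite{Le1} identified the slice filtration with a filtration by codimension of support; the variant with quasi-finite supports, due to Friedlander and Suslin, is discussed in \cite{Le2}. Our auxiliary Theorem \ref{t:stable} belongs to this circle of ideas.

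The passage to nonabelian targets depends on two deep results: the $\BP^1$-Freudenthal theorem of \cite{ABH}, and the strict homotopy invariance theorem of Garkusha and Panin \cite{GP}. Section \ref{ss:conn} adapts Gabber's effacement argument \cite{CHK}, and the treatment of the Ran space in Section \ref{s:chiral} follows \cite{Ga1,Ga2}.

\begin{remark}
For curves, our theorem is a motivic counterpart of that of \cite{GL}, and does not supersede it. The latter concerns the algebraic stack of bundles itself, and allows positive characteristic and non-split group schemes.
\end{remark}

\ssec{Conventions}

\sssec{}
Schemes are separated, and $\Sm_S$ is the category of smooth $S$-schemes of finite type. Presheaves, limits and colimits are meant in the $\infty$-categorical sense. We write $\Spc(S)$ and $\SHS(S)$ for the categories of $\BA^1$-invariant Nisnevich sheaves of spaces and of spectra on $\Sm_S$, and $L$ for either localization functor. The category of $\BP^1$-spectra is $\SH(S)$, and each of its objects has an underlying object of $\SHS(S)$. We put $S^{a,b}=S^{a-b}\wedge\BG_m^{\wedge b}$, and $F_Z(U)=\fib(F(U)\to F(U-Z))$.

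\sssec{}
A space is $m$-connective if it is $(m-1)$-connected, and a map is $m$-connective if its fibers are. For a Nisnevich sheaf, of spaces or of spectra, connectivity refers to stalks. An essentially smooth scheme is a noetherian cofiltered limit of smooth schemes along affine \'etale maps. Presheaves are extended to such schemes by taking colimits.

Colimits of presheaves commute with base change. Hence universality of an equivalence can be tested on base changes to representable presheaves.

\section{Motivic homotopy theory: recollections}

This section collects the known results that we use.

\ssec{Localization and descent}

\sssec{}\label{sss:L}
Let $\Sing F(U)=|F(U\times\Delta^\bullet)|$. The functor $L$ is the colimit of the iterates of $\Sing$ followed by Nisnevich sheafification. It preserves finite products, and $F\to LF$ is surjective on $\pi_0$-sheaves for a presheaf of spaces $F$; see \cite{MV}. It depends only on the restriction of a presheaf to affine schemes.

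\sssec{}\label{sss:Morel}
A Nisnevich sheaf of abelian groups on $\Sm_k$ is \emph{strictly $\BA^1$-invariant} if its Eilenberg--Mac Lane sheaf of spectra is $\BA^1$-invariant. By \cite[Chapters 5 and 6]{Mo2}, the homotopy sheaves of a pointed connected motivic space are strictly $\BA^1$-invariant when they are abelian. Hence a connected $E_\infty$-monoid in $\Spc(k)$ is of the form $\Omega^\infty A$ with $A\in\SHS(k)$.

By the stable connectivity theorem \cite{Mo1}, if a pointed motivic space $Y$ over $k$ is $m$-connective, so is the $S^1$-spectrum underlying $\Sigma^\infty_{\BP^1}Y$.

\sssec{}\label{sss:cdh}
The \emph{scdh topology} on $\Sm_k$ is generated by the Nisnevich covers and the covers $\{C\to T,\ \mathrm{Bl}_CT\to T\}$ with $C\subset T$ smooth and closed. We need three facts, for which see \cite[Section 4]{Vo} and \cite[Section 3]{CHSW}:
\begin{itemize}
\item every cdh cover of a smooth scheme is refined by an scdh cover;
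\item a presheaf of spectra whose homotopy presheaves vanish scdh-locally has zero scdh sheafification;
\item every object of $\SHS(k)$ is an scdh sheaf.
\end{itemize}
In particular, scdh-local equivalences of presheaves of spectra are motivic equivalences, and scdh covering sieves are stable equivalences.

\sssec{}\label{sss:GP}
A framed correspondence from $T$ to $T'$ consists of a closed subset $C\subset\BA^m_T$ finite over $T$, an \'etale neighborhood of $C$, $m$ functions on it that cut out $C$, and a map $g$ from it to $T'$. Over any base it induces a map $\Sigma^\infty_{\BP^1}T_+\to\Sigma^\infty_{\BP^1}T'_+$, compatibly with composition.

By a \emph{framed presheaf} we mean a presheaf of abelian groups on the category of framed correspondences which takes finite disjoint unions to products, and on which the correspondence $(0\times T\subset \BA^1_T,\,t,\,\mathrm{pr})$ acts as the identity. By \cite[Theorem 1.1]{GP}, \emph{the Nisnevich sheaf associated with an $\BA^1$-invariant framed presheaf on $\Sm_k$ is strictly $\BA^1$-invariant.}

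\ssec{Weak cellularity}\label{ss:cell}

\sssec{}\label{sss:cell}
Let $L^{a,b}$ be the localization of $\Spc(k)$ at the projections $S^{a,b}\times U\to U$, $U\in\Sm_k$. It preserves finite products. Let $O(S^{a,b})$ be the class of pointed motivic spaces $Y$ with $L^{a,b}Y\simeq\pt$, and put $\cC_n=O(S^{2n,n})$.

We refer to \cite[Section 3]{ABH} for the following properties. The class $O(S^{a,b})$ is closed under colimits, cofiber extensions, and smash products with arbitrary pointed spaces, and $\Sigma^{a',b'}$ sends it into $O(S^{a+a',b+b'})$. Its members are $(a-b)$-connective. It contains $O(S^{a',b'})$ when $b'\geq b$ and $a'-b'\geq a-b$.

If $F\to Y\to B$ is a fiber sequence with $B$ connected and $F\in O(S^{a,b})$, then $L^{a,b}Y\simeq L^{a,b}B$. Indeed, $Y\to B$ is the realization of the projections $F\times(\Omega B)^\bullet\to(\Omega B)^\bullet$.

\begin{theorem}[\cite{ABH}, Theorem 1 and Sections 3--4]\label{t:ABH}
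Let $a-b\geq 2$ and $b\geq 2$, and put $c=\min(2a-1,a+2b-1)$. If $Y\in O(S^{a,b})$, then the fiber of $Y\to\Omega^{2,1}\Sigma^{2,1}Y$ lies in $O(S^{c,2b})$. Moreover, $\Omega^{2,1}$ sends $O(S^{a+2,b+1})$ into $O(S^{a,b})$.
\end{theorem}

\sssec{}
Let $S\in\Sm_k$. An object of $\SHS(S)$ is \emph{$n$-effective} if it lies in the subcategory generated under colimits and shifts by the $\Sigma^{2n,n}\Sigma^\infty V_+$, $V\in\Sm_S$. This property is Nisnevich-local on $S$, because $E$ is the colimit of the objects $j_\sharp j^*E$ over the \v Cech nerve of a cover. For a pointed motivic space $Y$ over $S$, let $E(Y)\in\SHS(S)$ be the spectrum underlying $\Sigma^\infty_{\BP^1}Y$.

\begin{cor}\label{c:ABH}
Let $Y$ be locally in $O(S^{2n+i,n})$, with $n\geq 2$ and $i\geq 0$. Then the fiber of $Y\to\Omega^\infty E(Y)$ is locally in $O(S^{2n+i+1,n})$, and $E(Y)$ is $n$-connective and $n$-effective.
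\end{cor}

\begin{proof}
All the constructions commute with smooth base change, so we may take $S=\Spec k$. Put $a=2n+i$ and $b=n$. By Theorem \ref{t:ABH}, the fiber of
$$\Omega^{2r,r}\Sigma^{2r,r}Y\longrightarrow\Omega^{2r+2,r+1}\Sigma^{2r+2,r+1}Y$$
lies in $O(S^{c+2r,2n+r})\subset O(S^{c,2n})$. Taking extensions and a colimit, the fiber of $Y\to\Omega^\infty E(Y)$ lies in $O(S^{c,2n})$. As $c-2n\geq n+i+1$, the first claim follows.

Connectivity was recalled in \ref{sss:Morel}. By the first claim and \ref{sss:cell}, each space $\Omega^\infty\Sigma^rE(Y)=\Omega^\infty E(\Sigma^rY)$ lies in $\cC_n$. Its suspension spectrum is then $n$-effective, since $\Sigma^\infty_+$ inverts $S^{2n,n}\times U\to U$ modulo $n$-effective objects. Finally, $E(Y)=\colim_r\Sigma^{-r}\Sigma^\infty\Omega^\infty\Sigma^rE(Y)$.
\end{proof}

\ssec{Preconnectivity}

Call a map $f$ of presheaves of spaces on $\Sm_S$ \emph{$m$-preconnective} if $f(U)$ is $(m-\dim U)$-connective for every essentially smooth $S$-scheme $U$. We use the same term for a presheaf of spaces or spectra whose values satisfy this bound. The following lemma goes back to \cite{Mo1}; compare \cite{BK}. We include the proof since we need it for maps.

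\begin{lemma}\label{l:pre}
{\em(a)} A map of Nisnevich sheaves is $m$-preconnective as soon as the condition holds for henselian local $U$.

\noindent{\em(b)} The functor $L$ preserves $m$-preconnective maps.

\noindent Both statements also hold for presheaves of spectra in place of maps.
\end{lemma}

\begin{proof}
(a) We use induction on $e=\dim U$. Let $0\leq j\leq m-e$, and consider a lifting problem for $S^{j-1}\subset D^j$ against $f(U)$. Its solutions form a Nisnevich sheaf $\Phi$ on $U$. For $x\in U$, the space $\Phi(U^h_x)$ is non-empty by hypothesis, and $\Phi(U^h_x-x)$ is connected by induction.

Let $U_0$ be a maximal open subset with $\Phi(U_0)\neq\emptyset$. If $U_0\neq U$, let $x$ be a generic point of the complement. A section on $U_0$ and a section on $U^h_x$ are homotopic on $U^h_x-x$. Spreading out to an elementary Nisnevich square and gluing, we get a section on a larger open subset, a contradiction.

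(b) Sheafification preserves preconnectivity by (a), and so do filtered colimits. For $\Sing$, the map $f(U\times\Delta^p)$ is $(m-\dim U-p)$-connective, so the realization is $(m-\dim U)$-connective by the skeletal filtration \cite[Lemma 2.4]{ER}.

For a presheaf of spectra $F$, apply (a) to $\Omega^\infty\Sigma^rF\to\pt$ for all $r$. The proof of (b) is unchanged.
\end{proof}

\section{Rational sections of effective spectra}\label{s:stable}

\ssec{The vanishing theorem}

The goal of this section is to prove:

\begin{theorem}\label{t:stable}
If $E\in\SHS(X)$ is $q$-effective, then $L\,\Rat^q(E)=0$.
\end{theorem}

We extend the word ``small'' to closed subsets of any scheme $W$ \'etale over $X\times T$. It still means that the fibers over $T$ have dimension at most $d-q$.

\ssec{Two geometric lemmas}

The closure of the image of a small set need not be small. The first lemma repairs this locally on $T$.

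\begin{lemma}\label{l:flat}
Let $g:U\to W$ be a map of schemes \'etale over $X\times T$, and let $Z\subset U$ be small. There is an scdh cover $\{T_i\to T\}$ such that each $g(Z_{T_i})$ lies in a small subset of $W_{T_i}$.
\end{lemma}

\begin{proof}
Consider the $T$-schemes $T'$ of finite type such that $g(Z_{T'})$ lies in a closed subset of $W_{T'}$ with fibers of dimension at most $d-q$. They form a sieve. By \ref{sss:cdh} it suffices to show that this sieve is a cdh cover. By the description of the points of the cdh topology in \cite{GK}, it is enough to see that every map $\Spec V\to T$, with $V$ a valuation ring, factors through a member of the sieve. Intersecting $V$ with the residue field of the image of its generic point, we may assume that $V$ has finite rank.

Then $\Spec V$ is finite, so $Z_V$ and $W_V$ are noetherian topological spaces. Let $\xi$ be one of the finitely many generic points of $Z_V$, and let $\mathfrak p$ be its image in $\Spec V$. The reduced closure of $g(\xi)$ is integral, and is dominant and of finite type over the valuation ring $V/\mathfrak p$. Its generic fiber has dimension at most $d-q$, hence so do all its fibers \cite[14.3.10]{EGA}.

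The union of these closures contains $g(Z_V)$, and is the support of a finitely presented closed subscheme. Both the inclusion and the bound on fibers are constructible conditions on the base. They therefore descend to a finitely generated subalgebra of $V$.
\end{proof}

\begin{lemma}\label{l:move}
Let $T\in\Sm_k$ be affine, and let $W$ be affine and \'etale over $X\times T$. Let $M_p\subset\cO(W\times\Delta^p)^q$ be the set of tuples whose common zero locus is small over $T\times\Delta^p$. Then the simplicial set $M_\bullet$ is contractible.
\end{lemma}

\begin{proof}
We show that every boundary of a $p$-simplex can be filled. Compatible tuples on the faces extend to some $f\in\cO(W\times\Delta^p)^q$. Put $B=T\times\Delta^p$ and $h=t_0\cdots t_p$. Choose a closed embedding $W\subset\BA^N$, and let $\Pi$ be the vector space of polynomials of degree at most $m=\dim B$ on $\BA^N$. We look for a filler $f+hs$ with $s\in\Pi^q$. Over $\{h=0\}$ there is nothing to check.

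Let $b$ be a geometric point of $B$ with $h(b)\neq0$. Call $s$ bad at $b$ if the zero locus of $f+hs$ in the fiber $W_b$ has dimension greater than $d-q$. In that case, for some $i$, the zero locus of the first $i-1$ functions has a component $C$ of dimension $d-i+1\geq 1$ on which $f_i+hs_i$ vanishes. Once $s_1,\dots,s_{i-1}$ are fixed there are finitely many such $C$. Some coordinate is non-constant on $C$, and its powers of degree $0,\dots,m$ are linearly independent there. So each $C$ imposes at least $m+1$ independent affine conditions on $s_i$.

Thus the bad $s$ have codimension at least $m+1$. The constructible set of bad pairs $(b,s)$ has dimension less than $\dim\Pi^q$. Since $k$ is infinite, some $s\in\Pi^q$ is bad at no point.
\end{proof}

\ssec{Proof of Theorem \ref{t:stable}}

\sssec{Removing the localization}
Put $\rho(E)=L\,\Rat^q(E)$ for any Nisnevich sheaf of spectra $E$ on $\Sm_X$. Such sheaves are closed under colimits of presheaves, so $\rho$ preserves colimits.

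We claim that $\rho$ inverts motivic equivalences. Write $E^{\BA^1}(U)=E(U\times\BA^1)$. The assignment $Z\mapsto Z\times\BA^1$ gives a map
$$\Rat^q(E^{\BA^1})\longrightarrow\Rat^q(E)^{\BA^1}$$
compatible with the restrictions to $0$ and $1$. Hence $\rho$ identifies $\BA^1$-homotopic maps. So it inverts the sheafification of $\Sigma^\infty_+(V\times\BA^1)\to\Sigma^\infty_+V$ for all $V\in\Sm_X$, which proves the claim.

It now suffices to prove $\rho(E)=0$ when $E$ is the \emph{Nisnevich sheafification} of $\Sigma^\infty P$, where $P$ is the presheaf of pointed sets
$$P=(\BA^q\times V)_+\big/\bigl((\BA^q-0)\times V\bigr)_+,\qquad V\in\Sm_X.$$
We fix this $E$ for the rest of the proof.

\sssec{Localizing in the source}
Let $\cW$ be the category of pairs $(T,W)$, with $T\in\Sm_k$ and $W$ \'etale of finite type over $X\times T$. A morphism is a map $T'\to T$ together with a compatible map $W'\to W$. Preimages of small sets are small. For a presheaf $F$ on $\cW$ put
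$$F^\circ(T,W)=\colim_{Z\subset W\text{ small}}F(T,W-Z).$$
We regard $P$ and $E$ as presheaves on $\cW$ that depend only on $W$, and we put $R=E^\circ$. Then $R(T,X\times T)=\Rat^q(E)(T)$.

A presheaf $F$ on $\cW$ and an object $(T,W)$ give a presheaf $F_W:T'\mapsto F(T',W_{T'})$ on smooth $k$-schemes over $T$. As $\cW$ is fibered over $\Sm_k$, it inherits an scdh topology, and the sheafification functor $a$ is computed separately on each $F_W$. The same is true of $\Sing$, taken in the variable $T$. Both functors are exact on presheaves of spectra. Put
$$N=\Sing(aR).$$

If $Z\subset W$ is small, the small subsets of $W-Z$ correspond to the small subsets of $W$ that contain $Z$. So $R_W\to R_{W-Z}$ is an equivalence, and therefore
\begin{equation}\label{e:Ncirc}
N\overset{\sim}\longrightarrow N^\circ.
\end{equation}

\sssec{Descent}
We claim that $N(T,W)$ is a Nisnevich sheaf in $W$ for each fixed $T$.

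It vanishes on the empty scheme. Consider an elementary Nisnevich square with base $W$. For each of its vertices $g:U\to W$ put
$$R'_U(T')=\colim_{Z\subset W_{T'}\text{ small}}E\bigl(U_{T'}-g^{-1}Z\bigr).$$
The square formed by the $R'_U$ is a filtered colimit of cartesian squares, so it is cartesian. By Lemma \ref{l:flat}, every small subset of $U_{T'}$ lies in some $g^{-1}Z$, scdh-locally on $T'$. Hence $R'_U\to R_U$ is locally injective and locally surjective on homotopy presheaves, and $aR'_U\simeq aR_U$. The claim follows from the exactness of $a$ and $\Sing$.

\sssec{General position}
From now on we restrict to pairs $(T,W)$ with $T$ affine. We claim that the composite $E\to R\to N$ is null. By the previous step, it suffices to show that its restriction to $\Sigma^\infty P$ is null.

A section of $P$ is represented by a pair $(f,v)\in\cO(W)^q\times\Hom_X(W,V)$. Let $P'(T,W)$ be the quotient of $P(W)$ in which all pairs such that $f$ has small zero locus are collapsed. Such a pair becomes the base point when this locus is removed. So $P\to P^\circ$ factors through $P'$, and $\Sigma^\infty P\to N$ factors through $\Sing\Sigma^\infty P'$.

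Suppose $W$ is affine, and put $H_\bullet=\Hom_X(W\times\Delta^\bullet,V)$. Then $\Sing P'(T,W)$ is the cofiber of
$$M_\bullet\times H_\bullet\hookrightarrow\cO(W\times\Delta^\bullet)^q\times H_\bullet.$$
The first factors are contractible on both sides, by Lemma \ref{l:move}. So $\Sing\Sigma^\infty P'$ vanishes for affine $W$, and its Nisnevich sheafification in $W$ is zero. Any map from it to $N$ is therefore null, and the claim follows.

\sssec{End of the proof}
Apply $(-)^\circ$ to the null map $E\to R\to N$. The spectrum $R^\circ(T,W)$ is the colimit of $E(W-Z')$ over pairs $Z\subset Z'$ of small sets. The map $E^\circ\to R^\circ$ comes from the cofinal family of pairs with $Z=Z'$, so it is an equivalence. Hence $R^\circ\to N^\circ$ is null. By \eqref{e:Ncirc}, so is $R\to N$.

Now take $W=X\times T$. We find that
$$\Rat^q(E)\longrightarrow\Sing\bigl(a\,\Rat^q(E)\bigr)$$
is null as a map of presheaves on affine schemes. By \ref{sss:cdh} it is also a motivic equivalence. Hence $\rho(E)=0$. \qed

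\section{Duality for infinite loop spaces}\label{s:loop}

The functor $\Omega^\infty$ does not commute with $L$. To use Theorem \ref{t:stable} we must control the low homotopy sheaves of $\Rat^q(E)$.

\ssec{Local connectivity}\label{ss:conn}

\sssec{}\label{sss:Gabber}
We recall Gabber's presentation lemma \cite[Theorem 3.1.1]{CHK}. Let $D\subset T$ be a nowhere dense closed subscheme of a smooth $k$-scheme, and let $t\in D$. After shrinking $T$ around $t$, there are $V\in\Sm_k$ and an \'etale map $\varphi:T\to\BA^1_V$ such that $D$ is finite over $V$, the map $\varphi|_D$ is a closed embedding, and $\varphi^{-1}\varphi(D)=D$.

\begin{lemma}\label{l:eff}
Let $E\in\SHS(X)$ and $S\in\Sm_X$. Let $C\subset\BA^1_S$ be closed and finite over $S$, and let $F\subset S$ be a closed subset containing its image. Then $E_C(\BA^1_S)\to E_{\BA^1_F}(\BA^1_S)$ is zero on homotopy groups.
\end{lemma}

\begin{proof}
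By excision, a class extends to $E_C(\BP^1_S)$. Let $\beta$ be its image in $E_{\BP^1_F}(\BP^1_S)$. It vanishes at $\infty$, since $C$ misses that section. By $\BA^1$-invariance on $\BP^1-0$ it vanishes at $1$. By $\BA^1$-invariance again, it vanishes on $\BA^1_S$.
\end{proof}

\begin{prop}\label{p:conn}
Let $E\in\SHS(X)$ be $q$-connective.

\noindent{\em(a)} For $j\leq 0$, the presheaf $\pi_j\Rat^q(E)$ vanishes scdh-locally.

\noindent{\em(b)} If $q=d$ and $j<0$, then $\pi_j\Gr(E)$ and $\pi_j\Gamma(E)$ vanish Zariski-locally.
\end{prop}

\begin{proof}
Let $T$ be smooth and connected, with function field $K$. For $x\in X_K$ of codimension $c$, the spectrum $E_x(\Spec\cO_{X_K,x})$ is $(q-c)$-connective, by Lemma \ref{l:pre}(a) applied to the local scheme and its punctured spectrum. The coniveau filtration then shows that $\colim_ZE(X_K-Z)$, over closed $Z$ of codimension at least $q$, is $1$-connective. If $q=d$, it also shows that $E_Z(X_K)$ is $0$-connective for every closed $Z$.

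\medskip

(a) Let $\alpha\in\pi_jE(X\times T-Z)$ with $Z$ small. We argue by induction on $\dim T$. By the above, $\alpha$ vanishes on $X_K-Z_1$ for some $Z_1\supset Z_K$ of dimension at most $d-q$. By flattening \cite{RG} and resolution of singularities, there is a sequence of blow-ups $T'\to T$ in smooth nowhere dense centers such that the closure of $Z_1$ in $X\times T'$ is small. The centers and $T'$ form an scdh cover of $T$, and the induction hypothesis applies to the centers. So, replacing $T$ by $T'$ and enlarging $Z$, we may assume that $\alpha$ vanishes over $T-D$ for a nowhere dense closed $D$.

Work near a point of $D$, and choose $\varphi$ as in \ref{sss:Gabber}. Let $F\subset X\times V$ be the image of $Z\cap(X\times D)$. It is closed and small, because $D\to V$ is finite. Put
$$S=X\times V-F,\qquad U=X\times T-\bigl(Z\cup(F\times_VT)\bigr),\qquad C=S\times_VD.$$
The complement of $U$ is small. The scheme $C$ is finite over $S$ and is contained in $U$, and $U\to\BA^1_S$ is an \'etale neighborhood of it. Since $\alpha$ vanishes on $U-C$, its restriction to $U$ lies in the image of
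$$\pi_jE_C(U)\simeq\pi_jE_C(\BA^1_S)\longrightarrow\pi_jE(\BA^1_S)\longrightarrow\pi_jE(U).$$
This image is zero by Lemma \ref{l:eff}.

\medskip

(b) Let $\alpha\in\pi_jE_Z(X\times T)$, where $Z$ is small or is all of $X\times T$. It vanishes over $K$. So it comes from a class supported on $C=Z\cap(X\times D)$ for a nowhere dense closed $D$. Choose $\varphi$ as before, and let $F$ be the image of $C$ in $X\times V$. By excision and Lemma \ref{l:eff}, $\alpha$ dies when the support is enlarged to $Z\cup(F\times_VT)$. This set is small if $Z$ is. We note for later that it is finite over $T$ if $Z$ is.
\end{proof}

\ssec{From spectra to spaces}

\begin{lemma}\label{l:torsor}
Let $B$ be a pointed presheaf of spaces on $\Sm_k$ such that $\Omega B$ is motivically contractible. If $\pi_0B$ is Nisnevich-locally (resp., scdh-locally) trivial, then $\pt\to B$ is a universal motivic (resp., stable) equivalence.
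\end{lemma}

\begin{proof}
Given $T\to B$, put $P=T\times_B\pt$. The \v Cech nerve of $P\to T$ is $P\times(\Omega B)^\bullet$. Its realization is the sieve $T^0\subset T$ on which the map to $B$ is null. The map $P\to T^0$ is a motivic equivalence because $L$ preserves finite products. The sieve $T^0$ is covering by hypothesis.
\end{proof}

\begin{prop}\label{p:layer}
Let $E\in\SHS(X)$ be $q$-connective and $q$-effective, and suppose that it underlies an object of $\SH(X)$. Then $\pt\to\Omega^\infty\Rat^q(E)$ is a universal stable equivalence. If $q=d$, it is a universal motivic equivalence.
\end{prop}

We check the hypotheses of Lemma \ref{l:torsor} in the next three steps. Put $G_j=\pi_j\Rat^q(E)$.

\sssec{Transfers}
Consider a framed correspondence from $T$ to $T'$, with support $C$ and map $g$. Let $Z'\subset X\times T'$ be small, and let $Z\subset X\times T$ be the image of the preimage of $Z'$ in $X\times C$. As $C\to T$ is finite, $Z$ is closed and small.

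Multiplying by $X$ and shrinking the \'etale neighborhood, we obtain a framed correspondence over $X$ from $X\times T-Z$ to $X\times T'-Z'$. It acts on $\pi_jE$, since $E$ underlies a $\BP^1$-spectrum. These maps are compatible with composition and with enlargement of $Z$ and $Z'$. Thus $\pi_j\Gamma(E)\to G_j$ is a map of framed presheaves.

\sssec{The loop space}
Let $H=\Sigma^{-1}\tau_{\geq1}\Rat^q(E)$, where the truncation is taken sectionwise. We must show that $L\Omega^\infty H\simeq\pt$. By Proposition \ref{p:conn}(a), the map $\Sigma H\to\Rat^q(E)$ is an scdh-local equivalence. So $LH=0$ by Theorem \ref{t:stable}.

Let $M$ be the Nisnevich sheaf associated with
$$\pi_0\Sing\Omega^\infty H=\operatorname{coker}\bigl(i_1^*-i_0^*:G_1(-\times\BA^1)\to G_1\bigr).$$
This cokernel is an $\BA^1$-invariant framed presheaf, so $M$ is strictly $\BA^1$-invariant by \ref{sss:GP}. The canonical map from $H$ to the Eilenberg--Mac Lane sheaf of $M$ is then null. It is also surjective on $\pi_0$-sheaves. Hence $M=0$.

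It follows that $L\Omega^\infty H$ is a connected $E_\infty$-monoid in $\Spc(k)$. By \ref{sss:Morel}, the map $\Omega^\infty H\to L\Omega^\infty H$ is induced by a map $H\to A$ with $A\in\SHS(k)$. The latter is null because $LH=0$. By the universal property of $L$, the identity of $L\Omega^\infty H$ is null, as required.

\sssec{Connected components}
The presheaf $G_0$ vanishes scdh-locally by Proposition \ref{p:conn}(a). Let $q=d$. By Proposition \ref{p:conn}(b), the Nisnevich sheafification of $\Rat(E)$ is connective, and $\pi_0\Gamma(E)\to G_0$ is locally surjective.

The image of this map is a framed presheaf. It is $\BA^1$-invariant, being a presheaf quotient of an $\BA^1$-invariant presheaf. So the Nisnevich sheaf associated with $G_0$ is strictly $\BA^1$-invariant. The truncation map from $\Rat(E)$ to its Eilenberg--Mac Lane sheaf is then null by Theorem \ref{t:stable}. It is an isomorphism on $\pi_0$-sheaves, so $G_0$ vanishes Nisnevich-locally. This proves Proposition \ref{p:layer}. \qed

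\section{Proof of the main theorem}\label{s:proof}

\ssec{Resolving the target}

We state the last step in a form that can be used twice.

\begin{prop}\label{p:dev}
Let $S\in\Sm_k$ and $n\geq2$. Let $R$ be a functor from pointed motivic spaces over $S$ to pointed presheaves on $\Sm_k$, such that:
\begin{enumerate}
\item $R$ preserves finite limits;
\item for some constant $c$ and all $m$, it sends $m$-connective spaces to $(m-c)$-preconnective presheaves;
\item the map $\pt\to R(\Omega^\infty E)$ is a universal motivic (resp., stable) equivalence whenever $E$ is $n$-connective, $n$-effective, and underlies an object of $\SH(S)$.
\end{enumerate}
Then $\pt\to R(Y)$ is a universal motivic (resp., stable) equivalence for every $Y$ which is locally in $\cC_n$.
\end{prop}

\begin{proof}
Put $Y_0=Y$ and $Y_{i+1}=\fib(Y_i\to\Omega^\infty E(Y_i))$. By Corollary \ref{c:ABH}, the space $Y_i$ is locally in $O(S^{2n+i,n})$, hence $(n+i)$-connective, and (3) applies to $E(Y_i)$.

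Given $T\to R(Y)$ with $T\in\Sm_k$, put
$$P=T\times_{R(Y)}\pt,\qquad P_i=T\times_{R(Y)}R(Y_i).$$
By (1), the map $P_{i+1}\to P_i$ is a base change of $\pt\to R(\Omega^\infty E(Y_i))$. So every $P_i\to P_0=T$ is a motivic (resp., stable) equivalence. The map $P\to P_i$ is a base change of $\pt\to R(Y_i)$, so by (2) it is $(n+i-c-1)$-preconnective.

In the first case, Lemma \ref{l:pre}(b) shows that $LP\to LP_i\simeq LT$ is $(n+i-c-1)$-preconnective. This holds for all $i$, so $LP\to LT$ is an equivalence on every smooth scheme. In the second case, the cofiber of $\Sigma^\infty_+P\to\Sigma^\infty_+P_i$ is $(n+i-c)$-preconnective. Its localization is the cofiber of $L\Sigma^\infty_+P\to L\Sigma^\infty_+T$, which vanishes for the same reason.
\end{proof}

\sssec{Proof of Theorem \ref{t:main}}
Take $S=X$ and $R=\Rat^q$. Condition (1) holds because the colimit over $Z$ is filtered. Condition (2) holds with $c=d$ by Lemma \ref{l:pre}(a), as $\dim(X\times U-Z)\leq d+\dim U$. Since $\Rat^q$ commutes with $\Omega^\infty$ and $n\geq q$, condition (3) follows from Proposition \ref{p:layer}.

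This proves the assertions about $\pt\to\Rat^q(Y)$. The maps $\Gr^q(Y)\to\Gamma(Y)$ and $\Rat^q(\Omega Y)\to\pt$ are base changes of it. \qed

\ssec{The class of admissible targets}

\sssec{}\label{sss:codim}
If $U\in\Sm_k$ and $Z\subset U$ is closed of codimension at least $n$, then $U/(U-Z)\in\cC_n$. For smooth $Z$ this follows from the purity theorem \cite{MV}, by covering $Z$ with open sets on which the normal bundle is trivial. In general, let $Z'$ be the singular locus of $Z$, and use induction on $\dim Z$ and the cofiber sequence
$$(U-Z')/(U-Z)\to U/(U-Z)\to U/(U-Z').$$

\sssec{Proof of Corollary \ref{c:sharp}}
The category $\cC_d$ is presentable and closed under colimits, so its inclusion has a right adjoint $\tau_d$. By \ref{sss:codim}, the map $(\tau_dY)_Z(X\times T)\to Y_Z(X\times T)$ is an equivalence for every small $Z$. Hence $\Gr(\tau_dY)\simeq\Gr(Y)$, and Theorem \ref{t:main}(a) gives $L\,\Gr(Y)\simeq\Map(X,\tau_dY)$.

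If $X$ has a rational point, then $\tau_dY\to Y$ is a retract of $\Map(X,\tau_dY)\to\Map(X,Y)$. So the latter is an equivalence if and only if $Y\in\cC_d$. \qed

\begin{prop}\label{p:BG}
Let $G$ be split, semisimple and simply connected, and let $BG$ be the motivic localization of its bar construction. Then $BG\in\cC_2$.
\end{prop}

\begin{proof}
The skeletal filtration of $BG$ has quotients $(\Sigma G)^{\wedge m}$, $m\geq1$, so it suffices to show that $\Sigma G\in\cC_2$. The functor $\Lambda(U)=L^{4,2}\Sigma(U_+)$ preserves colimits. It inverts the projections $SL_2\times U\to U$, since $SL_2\simeq S^{3,2}$. By \ref{sss:codim} and the cofiber sequence $U/U'\to\Sigma U'_+\to\Sigma U_+$, it also inverts open embeddings $U'\subset U$ with complement of codimension at least $2$.

Let $\delta=(\delta_1,\dots,\delta_r):G\to\BA^r$ be given by the highest weight matrix coefficients of the fundamental representations. Let $A_i\subset\BA^r$ be the locus where $x_j\neq0$ for all $j\neq i$. Then $\delta^{-1}(A_i)$ is the big cell of the $i$-th minimal parabolic that strictly contains the Borel subgroup. It is the product of an affine space, $SL_2$, and $\BG_m^{r-1}$, with the $\delta_j$, $j\neq i$, as coordinates on the torus. Any intersection of two or more distinct $A_i$ equals $\BG_m^r$, and its preimage is the open Bruhat cell. So $\Lambda$ inverts $\delta$ over each $A_i$ and over all intersections, hence over $\bigcup A_i$.

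The complement of $\bigcup A_i$ has codimension at least $2$. So does its preimage, because the zero loci of the $\delta_i$ are distinct irreducible divisors. Thus $\Lambda(G)\simeq\Lambda(\BA^r)\simeq\Lambda(\pt)$, which gives $L^{4,2}\Sigma G\simeq\pt$.
\end{proof}

\section{Chiral homology of mapping spaces}\label{s:chiral}

In this section $q=d$, the field $k$ is algebraically closed, and $Y\in\cC_n$ with $n=\max(d,2)$. For any smooth $X$ and a presheaf $F$ on $\Sm_k$, put
$$\Gr^\fin_X(F)(T)=\colim_{Z\text{ finite over }T}F_Z(X\times T).$$
If $X$ is proper, this is $\Gr(F)$.

\ssec{The local Grassmannian}

\begin{prop}\label{p:local}
The map $\Omega^{2d,d}Y\to\Gr^\fin_{\BA^d}(Y)$, given by the support $Z=0\times T$, is a motivic equivalence.
\end{prop}

\begin{proof}
For a pointed motivic space or spectrum $F$ over $k$, put
$$R(F)(T)=\colim_Z\fib\bigl(F(\BP^d\times T-Z)\to F(\BP^{d-1}\times T)\bigr),$$
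where $Z\subset\BA^d\times T$ is finite over $T$. Let $\Gamma_c(F)$ be the term with $Z=\emptyset$. Then $\Gr^\fin_{\BA^d}(F)$ is the fiber of $\Gamma_c(F)\to R(F)$. The composite
$$\Omega^{2d,d}F\to\Gr^\fin_{\BA^d}(F)\to\Gamma_c(F)$$
is an equivalence, because $\BP^d-0$ is a line bundle over $\BP^{d-1}$. So it suffices to apply Proposition \ref{p:dev} to $R$. Conditions (1) and (2) hold as before, with $c=d+1$.

Let $E$ be as in (3), underlying $\mathbf E\in\SH(k)$. We have $\Gr^\fin_{\BA^d}(E)\simeq\Omega^{2d,d}E\oplus K$ with $R(E)\simeq\Sigma K$. The proof of Proposition \ref{p:conn}(b) shows that $K$ is locally connective. By Lemma \ref{l:torsor}, it remains to show that $\Omega^\infty K$ is motivically contractible.

For $p:Z\to T$ as above, purity and localization \cite[Section 2.4]{CD} give
$$E_Z(\BA^d\times T)\simeq\operatorname{map}_{\SH(T)}\bigl(p_*1_Z,\ \Sigma^{-2d,-d}\mathbf E_T\bigr).$$
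The right-hand side is covariant for all maps of finite $T$-schemes, compatibly with base change, and it ignores nilpotents. Pull a class back to $T\times\BA^1$, and push it forward along the map from $Z\times\BA^1$ to its image under $(z,s)\mapsto(sz,s)$. At $s=1$ we recover the class, and at $s=0$ we obtain a class supported at the origin. Classes supported at the origin remain so.

We thus get natural maps $h:\pi_jK(T)\to\pi_jK(T\times\BA^1)$ with $i_1^*h=\mathrm{id}$ and $i_0^*h=0$. So all the complexes $\pi_jK(T\times\Delta^\bullet)$ are acyclic, and $\Sing\tau_{\geq0}K=0$. As $\Omega^\infty$ commutes with realizations of connective spectra, $\Sing\Omega^\infty K\simeq\pt$.
\end{proof}

\ssec{Passing to the Ran space}

\sssec{}
For $T\in\Sm_k$ let $C_*(T)$ be the dual of its de Rham complex, and extend $C_*$ to presheaves by colimits. This functor satisfies the K\"unneth formula and inverts motivic equivalences. By cohomological descent, it also inverts maps that are locally weak equivalences for the h-topology.

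Let $\Ran X=\colim_IX^I$, the colimit being over non-empty finite sets and surjections. Its $T$-points are the non-empty finite subsets $S\subset X(T)$. Let $\Gamma_S$ be the union of the graphs of the members of $S$, and put
$$\Gr_{\Ran X}(T)=\bigsqcup_SY_{\Gamma_S}(X\times T),\qquad\pi:\Gr_{\Ran X}\to\Ran X.$$

\begin{lemma}\label{l:ran}
If $X$ is connected, then $C_*(\Gr_{\Ran X})\simeq C_*(\Gr^\fin_X(Y))$.
\end{lemma}

\begin{proof}
The natural map factors through $\Gr'(T)=\colim_SY_{\Gamma_S}(X\times T)$.

To treat $\Gr'\to\Gr^\fin_X(Y)$, it suffices to show that any $Z$ finite over $T$ lies in a union of graphs, h-locally on $T$. As in Lemma \ref{l:flat}, using \cite{GK}, we may work over a valuation ring $V$ of finite rank with algebraically closed fraction field. Each $V/\mathfrak p$ is normal with algebraically closed fraction field. So each reduced component of $Z_V$ is the graph of a map $\Spec V/\mathfrak p\to X$. This map extends to $\Spec V$, because $V$ is henselian and $X$ is smooth.

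Next, the monoid $M=\Ran X\sqcup\{\emptyset\}$ acts on $\Gr_{\Ran X}$ by enlarging $S$. The translation category of its action on $\Ran X(T)$ is filtered, and maps cofinally to the poset of the sets $S$. Hence $\Gr'$ is the presheaf of homotopy orbits. Since $C_*(\Ran X)=k$ by \cite[Proposition 4.3.3]{BD} and \cite[Appendix]{Ga1}, we have $C_*(M)=k[e]/(e^2-e)$. Thus $C_*(\Gr')$ is the image of the idempotent $e$ on $C_*(\Gr_{\Ran X})$. The map $(\pi,\mathrm{id})$ is a common section of the projection and the action $\Ran X\times\Gr_{\Ran X}\rightrightarrows\Gr_{\Ran X}$, and the projection is a homology equivalence. So $e$ acts as the identity.
\end{proof}

\ssec{Proof of Theorem \ref{t:chiral}}

\sssec{The factorization coalgebra}
For $f:T\to\Ran X$, the D-module $f_!\omega_T$ on $\Ran X$ is defined, since $f$ factors through some $X^I$ and $\omega_T$ is holonomic. Put
$$\cB=\pi_!\omega:=\colim_{T\to\Gr_{\Ran X}}f_!\omega_T.$$
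This construction commutes with external products and with \'etale base change.

For a non-empty finite set $J$, the union map $u:(\Ran X)^J_{\rm disj}\to\Ran X$ is \'etale. Its base change to $X^I$ is the disjoint union of the open subsets indexed by surjections $I\to J$ that appear in \cite[Lemma 2.3.4]{FG}. For disjoint $Z$ and $Z'$, Zariski descent gives $Y_{Z\sqcup Z'}\simeq Y_Z\times Y_{Z'}$. So the pullback of $\Gr_{\Ran X}$ along $u$ is the restriction of $(\Gr_{\Ran X})^J$, and
$$u^!\cB\simeq\cB^{\boxtimes J}|_{\rm disj}.$$
These equivalences are coherently compatible with refinement of partitions, because the product decompositions are. Thus $\cB$ is a factorization coalgebra; see \cite[Section 2.4]{FG}.

By \cite[Theorem 1.2.4 and Section 5.2]{FG}, $\cB$ is the Chevalley complex of a chiral Lie algebra $\cA_Y$ on $X$, and $\cA_Y[1]$ is the $!$-restriction of $\cB$ to $X$.

\sssec{Its chiral homology}
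Since $X$ is proper, the definition of chiral homology, Lemma \ref{l:ran} and Theorem \ref{t:main}(a) give
$$\int_X\cA_Y=\Gamma_{\rm DR}(\Ran X,\cB)\simeq C_*(\Gr_{\Ran X})\simeq C_*(\Gr(Y))\simeq C_*\bigl(\Map(X,Y)\bigr).$$

\sssec{Its fibers}
Let $x\in X$ be a closed point. Choose an open neighborhood $U$ and an \'etale map $U\to\BA^d$ sending $x$ to $0$. Consider the open subfunctor of $\Ran U$ where all pairs of members of $S$ avoid the closed set $U\times_{\BA^d}U-\Delta_U$. It contains $\{x\}$. It is \'etale over $\Ran\BA^d$, as its base change to $(\BA^d)^I$ is open in $U^I$. By Nisnevich excision, the pullbacks of $\Gr_{\Ran X}$ and $\Gr_{\Ran\BA^d}$ to it agree. So we may compute the $!$-fiber of $\cB$ at $0$ for $X=\BA^d$.

Let $\Gr_I$ be the pullback of $\Gr_{\Ran\BA^d}$ along $\Delta^I:(\BA^d)^I\to\Ran\BA^d$, and let $\cB_I$ be the $!$-pushforward of its dualizing sheaf to $(\BA^d)^I$. Then $\cB=\colim_I(\Delta^I)_*\cB_I$. The preimage of $\{0\}$ under $\Delta^I$ is the origin. So, by base change for pseudo-proper maps \cite[Section 1.5]{Ga2}, the $!$-fiber of $(\Delta^I)_*\cB_I$ at $\{0\}$ is that of $\cB_I$ at the origin.

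The D-module $\cB_I$ is equivariant for dilations. By the contraction principle \cite{DG}, its $!$-fiber at the origin is its compactly supported cohomology, which is $C_*(\Gr_I)$. Taking the colimit over $I$, the $!$-fiber of $\cB$ is
$$C_*(\Gr_{\Ran\BA^d})\simeq C_*\bigl(\Gr^\fin_{\BA^d}(Y)\bigr)\simeq C_*(\Omega^{2d,d}Y),$$
by Lemma \ref{l:ran} and Proposition \ref{p:local}. \qed

\begin{thebibliography}{CHSW}

\bibitem[ABH]{ABH} Asok, Aravind; Bachmann, Tom; Hopkins, Michael. On $\BP^1$-stabilization in unstable motivic homotopy theory. arXiv:2306.04631.

\bibitem[AF]{AF} Ayala, David; Francis, John. Factorization homology of topological manifolds. J. Topol. 8 (2015).

\bibitem[BD]{BD} Beilinson, Alexander; Drinfeld, Vladimir. Chiral algebras. AMS Colloquium Publications 51, 2004.

\bibitem[BK]{BK} Bouis, Tess; Kundu, Arnab. $\BA^1$-connectivity of motivic spaces. arXiv:2512.10712.

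\bibitem[CD]{CD} Cisinski, Denis-Charles; D\'eglise, Fr\'ed\'eric. Triangulated categories of mixed motives. Springer, 2019.

\bibitem[CHK]{CHK} Colliot-Th\'el\`ene, Jean-Louis; Hoobler, Raymond; Kahn, Bruno. The Bloch--Ogus--Gabber theorem. Fields Inst. Commun. 16 (1997).

\bibitem[CHSW]{CHSW} Corti\~nas, Guillermo; Haesemeyer, Christian; Schlichting, Marco; Weibel, Charles. Cyclic homology, cdh-cohomology and negative $K$-theory. Ann. of Math. 167 (2008).

\bibitem[DG]{DG} Drinfeld, Vladimir; Gaitsgory, Dennis. On a theorem of Braden. Transform. Groups 19 (2014).

\bibitem[EGA]{EGA} Grothendieck, Alexander. \'El\'ements de g\'eom\'etrie alg\'ebrique IV$_3$. Publ. Math. IH\'ES 28 (1966).

\bibitem[ER]{ER} Ebert, Johannes; Randal-Williams, Oscar. Semisimplicial spaces. Algebr. Geom. Topol. 19 (2019).

\bibitem[FG]{FG} Francis, John; Gaitsgory, Dennis. Chiral Koszul duality. Selecta Math. 18 (2012). arXiv:1103.5803.

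\bibitem[FL]{FL} Friedlander, Eric; Lawson, H. Blaine. Duality relating spaces of algebraic cocycles and cycles. Topology 36 (1997).

\bibitem[FV]{FV} Friedlander, Eric; Voevodsky, Vladimir. Bivariant cycle cohomology. In: Cycles, transfers, and motivic homology theories. Ann. of Math. Studies 143, 2000.

\bibitem[GK]{GK} Gabber, Ofer; Kelly, Shane. Points in algebraic geometry. J. Pure Appl. Algebra 219 (2015).

\bibitem[Ga1]{Ga1} Gaitsgory, Dennis. Contractibility of the space of rational maps. Invent. Math. 191 (2013).

\bibitem[Ga2]{Ga2} Gaitsgory, Dennis. The Atiyah--Bott formula for the cohomology of the moduli space of bundles on a curve. arXiv:1505.02331.

\bibitem[GL]{GL} Gaitsgory, Dennis; Lurie, Jacob. Weil's conjecture for function fields. Preprint, 2014; Volume I, Ann. of Math. Studies 199, 2019.

\bibitem[GP]{GP} Garkusha, Grigory; Panin, Ivan. Homotopy invariant presheaves with framed transfers. Camb. J. Math. 8 (2020). arXiv:1504.00884.

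\bibitem[HK]{HK} Hennion, Benjamin; Kapranov, Mikhail. Gelfand--Fuchs cohomology in algebraic geometry and factorization algebras. J. Amer. Math. Soc. 36 (2023).

\bibitem[Le1]{Le1} Levine, Marc. The homotopy coniveau tower. J. Topol. 1 (2008).

\bibitem[Le2]{Le2} Levine, Marc. Slices and transfers. arXiv:1003.1830.

\bibitem[Lu]{Lu} Lurie, Jacob. Higher Algebra. 2017.

\bibitem[Mo1]{Mo1} Morel, Fabien. The stable $\BA^1$-connectivity theorems. $K$-Theory 35 (2005).

\bibitem[Mo2]{Mo2} Morel, Fabien. $\BA^1$-algebraic topology over a field. Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[MV]{MV} Morel, Fabien; Voevodsky, Vladimir. $\BA^1$-homotopy theory of schemes. Publ. Math. IH\'ES 90 (1999).

\bibitem[RG]{RG} Raynaud, Michel; Gruson, Laurent. Crit\`eres de platitude et de projectivit\'e. Invent. Math. 13 (1971).

\bibitem[Sa]{Sa} Salvatore, Paolo. Configuration spaces with summable labels. In: Cohomological methods in homotopy theory. Progr. Math. 196, 2001.

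\bibitem[Su]{Su} Suslin, Andrei. Higher Chow groups and \'etale cohomology. In: Cycles, transfers, and motivic homology theories. Ann. of Math. Studies 143, 2000.

\bibitem[Vo]{Vo} Voevodsky, Vladimir. Unstable motivic homotopy categories in Nisnevich and cdh-topologies. J. Pure Appl. Algebra 214 (2010). arXiv:0805.4576.

\end{thebibliography}
\end{document}
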